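\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mH}{\mathbb{H}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator\Mon{Mon}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\lcm{lcm}

\numberwithin{equation}{section}

\begin{document}

\title[Monodromy groups of coverings of small genus]
{Monodromy groups of coverings of small genus, without the classification of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

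\begin{abstract}
Let $f\colon X\to Y$ be an indecomposable degree-$n$ covering of complex curves whose Galois closure has genus at least $2$. We show that some nonidentity element of its monodromy group moves only $O(g_X+\sqrt n)$ points. We deduce which monodromy groups can occur when $n$ is large and $g_X\le n^{2/3}/(\log n)^3$; the exponent $2/3$ is optimal. Our arguments avoid the classification of finite simple groups. In particular they remove it from the proofs of the Guralnick--Thompson conjecture and of the theorem of Neftin and Zieve.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsubsection*{The classification of monodromy groups}
Let $f\colon X\to Y$ be a branched covering of complex curves of degree $n$. Its \emph{monodromy group} $\Mon(f)$ is the Galois group of its Galois closure $\tilde X\to Y$, acting on the $n$ sheets. This action is primitive exactly when $f$ is \emph{indecomposable}, that is, not a composition of two coverings of smaller degree. Every transitive group is a monodromy group, but few groups remain once the genus $g_X$ is required to be small. The problem of finding them goes back to Chisini, Ritt and Zariski.

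Guralnick and Thompson \cite{GT} conjectured that, for fixed $g_X$, only finitely many simple groups that are neither cyclic nor alternating occur as composition factors of $\Mon(f)$. The proof occupies a long series of papers, including \cite{GT,Asch,Shih,Gur,LSa,GN,LSh}, and was completed by Frohardt and Magaard \cite{FM}. Building on these papers and on \cite{GS}, Neftin and Zieve \cite{NZ,NZ2} determined the monodromy groups themselves, for indecomposable coverings of fixed genus and large degree.

These proofs sort primitive groups by their Aschbacher--O'Nan--Scott type, and then go through the families provided by the classification of finite simple groups (CFSG). At the end of \cite[\S3]{NZ}, Neftin and Zieve suggest that CFSG may be avoidable except for almost simple groups. We show that it can be avoided altogether. The argument is short, treats all types of primitive groups at once, and allows the genus to grow as a power of the degree.

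\begin{thm}\label{thm:general}
There is an absolute constant $N$ such that every indecomposable covering $f\colon X\to Y$ of degree $n\ge N$ with
$g_X\le n^{2/3}/(\log n)^3$
satisfies one of the following:
\begin{enumerate}
\item $\Mon(f)=A_n$ or $S_n$;
\item $n=\ell(\ell-1)/2$, and $\Mon(f)$ is $A_\ell$ or $S_\ell$ acting on two-element sets;
\item $n=\ell^2$, and $A_\ell^2\le\Mon(f)\le S_\ell\wr S_2$ in the product action;
\item $g_{\tilde X}\le 1$, $n=p^i$ and $\Mon(f)\le C_p^i\rtimes C_k$, with $p$ prime, $i\le2$ and $k\le 6$.
\end{enumerate}
\end{thm}

The exponent $2/3$ cannot be increased, see Example~\ref{exam:sharp}. The Guralnick--Thompson conjecture follows, in a quantitative form.

\begin{cor}\label{cor:GT}
Let $f\colon X\to Y$ be any covering, and put $g=g_X$. Every nonabelian composition factor of $\Mon(f)$ is either alternating or a composition factor of a permutation group of degree $O\bigl((g+2)^{3/2}\log^{9/2}(g+2)\bigr)$. The implied constant is absolute.
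\end{cor}

\begin{rem}
For fixed genus, \cite[Theorem 1.1]{NZ} gives the above list of groups, and also the ramification types in cases (2)--(4). Once the group is known, those types are supplied by \cite[Theorem 1.4 and Proposition 9.5]{NZ} and \cite[Theorem 1.2]{NZ2}, which do not use CFSG. Thus Theorem~\ref{thm:general} makes all of \cite[Theorem 1.1]{NZ} independent of CFSG.
\end{rem}

\subsubsection*{Main result}
The \emph{minimal degree} $\mu(G)$ of a permutation group $G$ is the least number of points moved by a nonidentity element. Theorem~\ref{thm:general} comes from the following inequality, which holds in every genus.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every indecomposable covering $f\colon X\to Y$ of degree $n\ge2$ with $g_{\tilde X}\ge2$ satisfies
\[
\mu(\Mon(f))\le C\,(g_X+\sqrt n).
\]
\end{thm}

Both terms have the correct order of magnitude, again by Example~\ref{exam:sharp}. For comparison, the general lower bounds on $g_X$ in \cite[Theorem 1.4]{NZ} and \cite[Theorem 1.2]{NZ2} have order $\ell$ for actions of $A_\ell$ and $S_\ell$, and order $n^{1-1/t}$ for product type with $t$ factors. They do not grow with the minimal degree. We have not computed $C$ or $N$.

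\subsubsection*{About the proof}
From the theory of permutation groups, Theorem~\ref{thm:main} uses only the elementary bounds of Bochert and Pyber for doubly transitive groups. To deduce Theorem~\ref{thm:general} we add a combinatorial theorem of Sun and Wilmes. These three results are stated in Theorem~\ref{thm:quoted}.

Put $G=\Mon(f)$, and suppose that $\mu=\mu(G)$ is much larger than $g_X+\sqrt n$. The first half of the proof is geometric. The ramification of the components of $X\times_YX$ over $X$ defines a $G$-invariant pseudometric on the sheets. Castelnuovo's inequality bounds the distance between two sheets in terms of the corresponding subdegree. In the other direction, the mean distance is at least a constant multiple of $\mu$. From these two facts we show that $G$ has bounded rank, that $\mu$ is linear in $n$, and that $\log\abs G=O(\log^3n)$. Castelnuovo's inequality was brought into the subject in \cite[\S8]{NZ}, and our bound on the mean distance adapts the idea of Do and Zieve used in \cite[\S7]{NZ}. We also use Babai's distinguishing points \cite{Bab}.

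The groups that survive include the classical groups over small fields acting on subspaces, which were the last case of the Guralnick--Thompson conjecture to be settled. The second half of the proof excludes them without identifying them. A variant of the fixed point ratio argument of \cite{GT,Gur} gives a normal subgroup of bounded index, generated by boundedly many elements that each fix a positive proportion of the sheets. We prove that the centralizer of such an element in a minimal normal subgroup $B$ has index $\abs B^{o(1)}$. These centralizers therefore intersect nontrivially, which is impossible.

For groups of Lie type, relations between fixed points and class sizes are a main tool of \cite{LSh}. Our substitute is an inequality for the orbits of an arbitrary subgroup of $B$ (Proposition~\ref{prop:entropy}). Its proof follows Ball's argument that Brascamp--Lieb extremizers are closed under convolution, as applied to finite groups in \cite[\S6]{BJ}, by means of an entropy computation like the fibring inequality of \cite{GGMT}.

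Section~\ref{sec:reduction} derives the above results from Theorems~\ref{thm:rank} and~\ref{thm:centralizer}, one for each half of the proof. The former is proved in Sections~\ref{sec:castel}--\ref{sec:rank}, and the latter in Sections~\ref{sec:entropy}--\ref{sec:centralizer}.

\section{Preliminaries and notation}

\subsection{Monodromy and ramification}\label{sec:prelim}
Curves are smooth, projective and connected over $\mC$. Groups act on the right, and logarithms are natural. A random element of a finite set is uniformly distributed unless we say otherwise. If a group $G$ acts on $\Omega$ and $S\subseteq\Omega$, then $G_S$ is the pointwise stabilizer of $S$. We write $\supp x$ for the set of points moved by $x\in G$.

Let $f\colon X\to\mP^1$ have degree $n$, and let $G=\Mon(f)$ act on the set $\Omega$ of sheets. Then $G$ is generated by branch cycles $x_1,\dots,x_r\ne1$ with $x_1\cdots x_r=1$. Let $e_s$ be the order of $x_s$, and let $\ell_s(i)$ be the length of the cycle of $x_s$ through $i\in\Omega$. The Riemann--Hurwitz formula for $f$ reads
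\begin{equation}\label{equ:RH}
\sum_{s=1}^r\Bigl(1-\mE_{i\in\Omega}\frac1{\ell_s(i)}\Bigr)=2+\frac{2g_X-2}{n}.
\end{equation}
If $g_{\tilde X}\ge 2$, then $\sum_s(1-1/e_s)>2$, and hence, as in Hurwitz's bound on automorphism groups,
\begin{equation}\label{equ:hyperbolic}
\sum_{s=1}^r\Bigl(1-\frac1{e_s}\Bigr)\ge2+\frac1{42}.
\end{equation}

\subsection{Primitive groups}
Let $G$ be primitive on $\Omega$, with $\abs\Omega=n$. The \emph{rank} of $G$ is the number of orbits of a point stabilizer $G_i$. Their lengths are the \emph{subdegrees}; the orbit $\{i\}$ gives the trivial subdegree. For $i\neq j$, let $\Gamma(i,j)$ be the undirected graph whose edges are the images of $\{i,j\}$ under $G$. It is connected, since $G$ is primitive.

\begin{lem}\label{lem:metric}
Let $G$ be primitive of rank at most $R$, and let $\theta$ be a $G$-invariant pseudometric on $\Omega$. Then $\theta(i,j)\ge(\max\theta)/R$ whenever $i\ne j$.
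\end{lem}
\begin{proof}
The spheres about $i$ in $\Gamma(i,j)$ are $G_i$-invariant, so this graph has diameter less than $R$. Each of its edges has $\theta$-length $\theta(i,j)$.
\end{proof}

Each of the following results was proved without CFSG.

\begin{thm}\label{thm:quoted}
Let $G$ be a primitive group of sufficiently large degree $n$.
\begin{enumerate}
\item[(a)] \textup{(Bochert; see \cite[\S5.4]{DM})} If $G$ is doubly transitive and does not contain $A_n$, then $\mu(G)\ge n/4$.
\item[(b)] \textup{(Pyber \cite{Pyb})} Under the same hypothesis, $\log\abs G=O(\log^3n)$.
\item[(c)] \textup{(Sun--Wilmes \cite[Corollary 1.6]{SW})} Either $\log\abs G=O(n^{1/3}\log^{7/3}n)$, or $G$ is one of the groups in cases \textup{(1)--(3)} of Theorem~\ref{thm:general}.
\end{enumerate}
\end{thm}

\subsection{Setup}\label{sec:setup}
Given an indecomposable covering $f\colon X\to\mP^1$, we keep the notation of Section~\ref{sec:prelim} and put $g=g_X$ and $\mu=\mu(G)$. A sequence of such coverings is \emph{critical} if each term has $g_{\tilde X}\ge2$, and
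\[
g=o(\mu)\qquad\text{and}\qquad\sqrt n=o(\mu).
\]
Then $n$ and $\mu$ tend to infinity, and every subsequence is critical. We discard finitely many terms whenever convenient; for instance, we assume that $G$ does not contain $A_n$. When working with a critical sequence, implied constants depend only on the sequence. So does the positive constant $c$, whose value may change from one occurrence to the next.

\section{Reduction to groups of bounded rank}\label{sec:reduction}

Here we deduce the results of the introduction from the next two theorems. The second of them concerns permutation groups only.

\begin{thm}\label{thm:rank}
In a critical sequence, the rank of $G$ is bounded, $\mu\ge cn$, and $\log\abs G=O(\log^3n)$.
\end{thm}

\begin{thm}\label{thm:centralizer}
Fix $\eps,\alpha\in(0,1)$ and $R\ge2$, and let $n$ be sufficiently large. Let $G$ be a primitive group of degree $n$ and rank at most $R$, with $\log\abs G\le\log^4n$. Let $B$ be a minimal normal subgroup of $G$. Then every $h\in G$ with at least $\eps n$ fixed points satisfies
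\[
[B:C_B(h)]\le\abs B^{2\alpha}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorems \ref{thm:rank} and \ref{thm:centralizer}]
If $g_Y\ge2$, then $g_X>n\ge\mu$. If $g_Y=1$, then $f$ is ramified because $g_{\tilde X}\ge2$. Each branch point contributes at least $\mu/2$ to the Riemann--Hurwitz formula, so $\mu\le4g_X$. Hence, if the theorem is false, there is a critical sequence.

{\bf Step I:} {\it The limiting ramification.}
Since $\mu\ge cn$ by Theorem~\ref{thm:rank} and $r\mu/2\le2n+2g$, the number $r$ is bounded. After passing to a subsequence we may assume that $r$ is constant, and that for all $s$ and $k\ge1$ the proportion of points lying in $k$-cycles of $x_s$ has a limit $\pi_s(k)$. Cycles longer than $K$ contribute at most $1/K$ to each mean in \eqref{equ:RH}. So we may pass to the limit there, and obtain
\begin{equation}\label{equ:RH-limit}
\sum_{s=1}^r\Bigl(1-\sum_{k\ge1}\frac{\pi_s(k)}k\Bigr)=2.
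\end{equation}
Let $k_s$ be the greatest common divisor of the integers $k$ with $\pi_s(k)>0$, and put $k_s=\infty$ if there are none. Then $\sum_k\pi_s(k)/k\le1/k_s$.

Suppose that equality holds for every $s$. If $k_s$ is finite, this forces $\pi_s(k_s)=1$. Then $x_s^{k_s}$ moves $o(n)$ points, and so is trivial because $\mu\ge cn$. Thus $e_s\le k_s$ for all $s$, and \eqref{equ:RH-limit} contradicts \eqref{equ:hyperbolic}. Hence some inequality is strict, and
\begin{equation}\label{equ:spherical}
\sum_{s=1}^r\Bigl(1-\frac1{k_s}\Bigr)<2.
\end{equation}

{\bf Step II:} {\it Generators with many fixed points.}
Put $F=\langle y_1,\dots,y_r\mid y_1\cdots y_r=1\rangle$, and let $F_0$ be the subgroup generated by all conjugates of the elements $y_s^k$ with $\pi_s(k)>0$. Then $F/F_0$ is obtained from $F$ by imposing $y_s^{k_s}=1$ for each finite $k_s$. By \eqref{equ:spherical}, at most three of the $k_s$ exceed $1$. If three do, then $F/F_0$ is a spherical triangle group. Otherwise at most one $k_s$ is infinite, and $F/F_0$ is finite cyclic. So $F_0$ has finite index in $F$ and is finitely generated. It is therefore generated by a finite number $t\ge1$ of the above conjugates.

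None of this depends on the term of the sequence. Applying the surjections $F\to G$, $y_s\mapsto x_s$, we get a constant $\eps>0$ and, in each term, a normal subgroup $G_0=\langle h_1,\dots,h_t\rangle$ of bounded index in $G$, such that each $h_j$ fixes at least $\eps n$ points.

{\bf Step III:} {\it The contradiction.}
Let $B$ be a minimal normal subgroup of $G$. By Theorem~\ref{thm:rank} we may apply Theorem~\ref{thm:centralizer}, with $\alpha=1/(4t)$. This gives
\[
[B:C_B(G_0)]\le\prod_{j=1}^t[B:C_B(h_j)]\le\abs B^{1/2}.
\]
So $C_B(G_0)$ is a nontrivial normal subgroup of $G$, and must equal $B$. As $G$ is primitive, $B$ is transitive. Each $h_j$ commutes with $B$ and fixes a point, so $h_j=1$. Thus $G_0=1$ and $\abs G$ is bounded, although $\abs G\ge n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose first that $g_{\tilde X}\le1$. If $g_Y=1$, then $f$ is an isogeny of prime degree. If $g_Y=0$ and $n>10$, then $f$ is as in (4) by \cite[Proposition 9.5]{NZ}, which follows from the description of the finite automorphism groups of curves of genus $0$ and $1$.

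Now let $g_{\tilde X}\ge2$. By adding one point at a time, we find $S\subseteq\Omega$ with $G_S=1$ and $\abs S\le\log_2\abs G$. Let $h\in G$ move exactly $\mu$ points. The support of every conjugate of $h$ meets $S$, and the mean size of the intersection is $\mu\abs S/n$. Hence, by Theorem~\ref{thm:main},
\[
\log_2\abs G\ge\abs S\ge\frac n\mu\ge\frac{n^{1/3}\log^3n}{2C}
\]
for large $n$. Theorem~\ref{thm:quoted}(c) now gives one of (1)--(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GT}]
If $f=f_1\circ f_2$, then the kernel of $\Mon(f)\to\Mon(f_1)$ is a subdirect product of normal subgroups of copies of $\Mon(f_2)$. So each composition factor of $\Mon(f)$ is one of $\Mon(f_1)$ or of $\Mon(f_2)$. Every curve covered by $X$ has genus at most $g$, so we may assume that $f$ is indecomposable. The groups listed in Theorem~\ref{thm:general} have only cyclic and alternating composition factors. In all other cases $n<N$ or $n^{2/3}<g\log^3n$, which gives the stated bound.
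\end{proof}

\begin{exam}\label{exam:sharp}
The polynomial $x^{\ell-1}(x-1)$ has monodromy group $S_\ell$. Its branch cycles are an $\ell$-cycle, an $(\ell-1)$-cycle and a transposition. Fix $k\ge2$, let $\ell$ be large, and let $f\colon X\to\mP^1$ be the indecomposable covering given by the action on $k$-element sets, so that $n=\binom\ell k$. Put $b=\binom{\ell-2}{k-1}$. Every nonidentity element moves at least $b$ sets, and a transposition moves exactly $2b$. Hence $b\le\mu\le2b$, and Riemann--Hurwitz gives $2g_X-2\le b$.

For $k\ge3$ we have $\sqrt n=o(\mu)$, so the term $g_X$ in Theorem~\ref{thm:main} has the right order. For $k=2$ we have $g_X=0$ by \cite[\S4]{NZ}, while $\mu$ has order $\sqrt n$. For $k=3$ we get coverings of genus $O(n^{2/3})$ that are not listed in Theorem~\ref{thm:general}.
\end{exam}

\section{Castelnuovo's inequality and almost Galois ramification}\label{sec:castel}

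In this section $f\colon X\to\mP^1$ is a single covering, with the notation of Section~\ref{sec:setup}. We record its ramification in a conjugation-invariant measure $\nu$ on $G$:
\[
\nu(A):=n\sum_{s=1}^r\Pr\bigl[a^{-1}x_s^ka\in A\bigr]\qquad(A\subseteq G),
\]
where $a\in G$ and $k\in\mathbb Z/e_s\mathbb Z$ are random and independent. For $S\subseteq\Omega$ put $Y_S=\tilde X/G_S$. By the orbit counting lemma, $x_s$ has $[G:G_S]\Pr[a^{-1}x_s^ka\in G_S]$ cycles on the cosets of $G_S$. The Riemann--Hurwitz formula for $Y_S\to\mP^1$ therefore becomes
\begin{equation}\label{equ:genus-YS}
2g_{Y_S}-2=[G:G_S]\Bigl(r-2-\frac{\nu(G_S)}n\Bigr).
\end{equation}

\begin{prop}\label{prop:castel}
Let $S\subseteq\Omega$ and $j\in\Omega$, and let $d$ be the length of the $G_S$-orbit of $j$. Then
\[
\nu\bigl(\{x\in G_S: j^x\ne j\}\bigr)\le2(g+d-1).
\]
\end{prop}
\begin{proof}
Put $S'=S\cup\{j\}$. The curve $Y_{S'}$ covers $Y_S$ with degree $d$, and covers $Y_{\{j\}}\cong X$ with degree $d'=[G:G_{S'}]/n$. Its function field is the compositum of theirs. So Castelnuovo's inequality \cite[Theorem 3.11.3]{Stich} gives
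\[
g_{Y_{S'}}\le d\,g_{Y_S}+d'g+(d-1)(d'-1).
\]
Together with \eqref{equ:genus-YS}, this yields
\[
d'\bigl(\nu(G_S)-\nu(G_{S'})\bigr)=(2g_{Y_{S'}}-2)-d\,(2g_{Y_S}-2)\le2d'(g+d-1).\qedhere
\]
\end{proof}

For $i,j\in\Omega$, let $\delta(i,j)$ be the $\nu$-measure of the set of elements that fix $i$ and move $j$. Since $\nu(G_i)=\nu(G_j)$, this is half the measure of the symmetric difference of $G_i$ and $G_j$. Thus $\delta$ is a $G$-invariant pseudometric, and Proposition~\ref{prop:castel} gives
\begin{equation}\label{equ:subdegree}
\abs{j^{G_i}}\ge\tfrac12\delta(i,j)-g.
\end{equation}
Let $\chi$ be the mean of $\delta$ over $\Omega\times\Omega$. If $\chi$ is small, then the ramification of $f$ resembles that of a Galois covering. The next proposition exploits this.

\begin{prop}\label{prop:chi}
Assume that $g_{\tilde X}\ge2$.
\begin{enumerate}
\item We have $\mu\le84g+504\chi$.
\item If $2g+4\chi\le n/84$, then there is a random nonidentity element $\tau$ of $G$, with a conjugation-invariant distribution, such that $\abs{\supp\tau}\le2688\chi$ always holds and $\Pr[\tau\in A]\le672\,\nu(A)/n$ for all $A\subseteq G$.
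\end{enumerate}
\end{prop}
\begin{proof}
We have $\chi=\sum_s\chi_s$, where
\[
\chi_s=n\,\mE_{i,j\in\Omega}\Bigl(\frac1{\ell_s(i)}-\frac1{\lcm(\ell_s(i),\ell_s(j))}\Bigr).
\]
The expression in parentheses is nonnegative, and is at least $1/(2\ell_s(i))$ when $\ell_s(i)<\ell_s(j)$. Let $m_s$ be a value of $\ell_s$ that is a median, so that each of $\ell_s\le m_s$ and $\ell_s\ge m_s$ holds on at least half of $\Omega$. Considering first the pairs with $\ell_s(i)<m_s\le\ell_s(j)$, and then those with $\ell_s(i)\le m_s<\ell_s(j)$, we get
\[
\sum_{i\,:\,\ell_s(i)<m_s}\frac1{\ell_s(i)}\le4\chi_s
\qquad\text{and}\qquad
\abs{\{j:\ell_s(j)>m_s\}}\le4m_s\chi_s.
\]
The first bound shows that at most $4m_s\chi_s$ points have $\ell_s<m_s$. Consequently
\begin{equation}\label{equ:median}
\mE_i\frac1{\ell_s(i)}\le\frac1{m_s}+\frac{4\chi_s}n
\qquad\text{and}\qquad
\abs{\supp x_s^{m_s}}\le8m_s\chi_s.
\end{equation}
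By \eqref{equ:RH}, it follows that
\begin{equation}\label{equ:median-sum}
\sum_s\Bigl(1-\frac1{m_s}\Bigr)\le2+\frac{2g+4\chi}n.
\end{equation}
Note that $m_s$ divides $e_s$, and put $I=\{s:m_s\ne e_s\}$. Subtracting \eqref{equ:median-sum} from \eqref{equ:hyperbolic} gives
\begin{equation}\label{equ:I}
\frac1{42}\le\frac{2g+4\chi}n+\sum_{s\in I}\frac1{m_s}.
\end{equation}
For $s\in I$ we have $x_s^{m_s}\ne1$, so $1/m_s\le8\chi_s/\mu$ by \eqref{equ:median}. Since $\mu\le n$, we obtain $1/42\le(2g+12\chi)/\mu$, which is (1).

Under the hypothesis of (2), at most four of the $m_s$ exceed $1$ by \eqref{equ:median-sum}, and $\sum_{s\in I}1/m_s\ge1/84$ by \eqref{equ:I}. So $m_s\le336$ for some $s\in I$. Let $\tau$ be a random conjugate of a random nonidentity element of $\langle x_s^{m_s}\rangle$. The bound on its support follows from \eqref{equ:median}. A random power of $x_s$ is a nonidentity element of $\langle x_s^{m_s}\rangle$ with probability $1/m_s-1/e_s\ge1/(2m_s)\ge1/672$. Hence $\nu(A)\ge n\Pr[\tau\in A]/672$.
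\end{proof}

\section{Proof of Theorem \ref{thm:rank}}\label{sec:rank}

Fix a critical sequence. By Proposition~\ref{prop:chi}(1),
\begin{equation}\label{equ:chi-mu}
\chi\ge c\mu\qquad\text{and}\qquad g=o(\chi).
\end{equation}
Let $d_{\max}$ be the largest subdegree of $G$. Following \cite{Bab}, we say that $z\in\Omega$ \emph{distinguishes} $u$ and $v$ if these points lie in different $G_z$-orbits. The number $D(u,v)$ of such $z$ is a $G$-invariant pseudometric. Each $z$ distinguishes at least $n(n-d_{\max})$ ordered pairs, so
\begin{equation}\label{equ:distinguish}
\max D\ge n-d_{\max}.
\end{equation}
The theorem follows from two propositions.

\begin{prop}\label{prop:subdegrees}
We have $n-d_{\max}=O(\mu)$, and every nontrivial subdegree is at least $c\mu$. In particular the rank of $G$ is bounded.
\end{prop}

\begin{prop}\label{prop:linear}
We have $\mu\ge cn$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
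It remains to bound $\abs G$. For doubly transitive $G$ we use Theorem~\ref{thm:quoted}(b). Otherwise $G$ has at least two nontrivial subdegrees, so $n-d_{\max}\ge cn$ by the two propositions. By \eqref{equ:distinguish} and Lemma~\ref{lem:metric}, $D(u,v)\ge cn$ for all $u\ne v$. Hence, with positive probability, a set $S$ of $O(\log n)$ random points contains a distinguishing point for every pair $u\neq v$. Then $G_S=1$, and so $\log\abs G=O(\log^2n)$.
\end{proof}

For Proposition~\ref{prop:subdegrees} we need the following observation.

\begin{lem}\label{lem:path}
Let $u_0,\dots,u_t\in\Omega$ satisfy $\delta(u_{k-1},u_k)=\eta$ for $1\le k\le t$, and $\delta(u_0,u_t)\ge\chi/5$. Then these points meet at least $\chi/(10\eta)-1$ distinct $G_{u_0}$-orbits of length at least $\chi/40$.
\end{lem}
\begin{proof}
Note that $\eta>0$. The numbers $\delta(u_0,u_k)$ start at $0$, change by at most $\eta$ at each step, and reach $\chi/5$. So every interval $[y,y+\eta)\subseteq[\chi/10,\chi/5]$ contains one of them. Points at different distances from $u_0$ lie in different $G_{u_0}$-orbits. By \eqref{equ:subdegree} and \eqref{equ:chi-mu}, an orbit at distance at least $\chi/10$ has length at least $\chi/20-g\ge\chi/40$.
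\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:subdegrees}]
Let $h\in G$ move exactly $\mu$ points, choose $i\in\supp h$, and put $\Gamma=\Gamma(i,i^h)$. Write $\dist$ for the distance in $\Gamma$ and $\Delta$ for its diameter. No fixed point of $h$ distinguishes $i$ and $i^h$. Hence
\begin{equation}\label{equ:edge}
D(u,v)\le\mu\qquad\text{for every edge $\{u,v\}$ of $\Gamma$.}
\end{equation}

{\bf Step I:} {\it The diameter $\Delta$ is bounded.}
We may assume that $\Delta\ge3$. Put $\rho=\lfloor\Delta/3\rfloor$, so that $\Delta\le5\rho$. By \eqref{equ:edge}, the sum
\[
\sum_{z\in\Omega}\abs{\dist(z,u)-\dist(z,v)}
\]
is at most $\mu$ when $\{u,v\}$ is an edge, and hence at most $\Delta\mu$ for all $u,v$. Take $\dist(u,v)=\Delta$, and let $U$ be the ball of radius $\rho$ about $u$. Each $z\in U$ contributes at least $\Delta-2\rho\ge\Delta/3$ to the sum. Thus $\abs U\le3\mu$.

Some two points have $\delta$-distance at least $\chi$. A geodesic in $\Gamma$ joining them splits into at most five paths of length at most $\rho$, and the ends of one of these have $\delta$-distance at least $\chi/5$. By transitivity we may assume that this path starts at $u$. It then lies in the $G_u$-invariant set $U$. With $\eta=\delta(i,i^h)$, Lemma~\ref{lem:path} gives
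\[
\Bigl(\frac\chi{10\eta}-1\Bigr)\frac\chi{40}\le3\mu=O(\chi),
\]
so $\eta\ge c\chi$. By \eqref{equ:subdegree} and \eqref{equ:chi-mu}, $\Gamma$ has valency at least $c\mu$. On a geodesic from $u$ to $v$, consider the vertices whose distance from $u$ is a multiple of $3$ less than $\rho$. There are at least $\rho/3$ of them, and their neighborhoods are disjoint subsets of $U$. Hence $\rho$ is bounded, and so is $\Delta$.

{\bf Step II:} {\it The subdegrees.}
By \eqref{equ:distinguish} and \eqref{equ:edge}, $n-d_{\max}\le\Delta\mu=O(\mu)$. Now let $u\ne v$ be arbitrary. Apply Lemma~\ref{lem:path} to a path in $\Gamma(u,v)$ whose ends have $\delta$-distance at least $\chi$. Leaving out a longest orbit, we get
\[
\Bigl(\frac\chi{10\,\delta(u,v)}-2\Bigr)\frac\chi{40}\le n-d_{\max}=O(\chi).
\]
So $\delta(u,v)\ge c\chi$, and $\abs{v^{G_u}}\ge c\mu$ by \eqref{equ:subdegree} and \eqref{equ:chi-mu}.
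\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Suppose not, and pass to a subsequence with $\mu=o(n)$.

{\bf Step I:} {\it A graph of valency comparable to $\mu$.}
By Proposition~\ref{prop:subdegrees}, $d_{\max}=n-O(\mu)>n/2$. Call $u$ and $v$ \emph{distant} if $v$ lies in the longest $G_u$-orbit. The ordered distant pairs form the unique largest orbit of $G$ on $\Omega\times\Omega$, so this relation is symmetric. Call two distinct points \emph{neighbors} if they are not distant. Let $N(u)$ be the set of neighbors of $u$, and put $N[u]=N(u)\cup\{u\}$.

By Theorem~\ref{thm:quoted}(a), $G$ is not doubly transitive. So $k:=\abs{N(u)}$ satisfies $c\mu\le k=O(\mu)$. The invariant pseudometric $\abs{N[u]\setminus N[v]}$ has mean $(k+1)(1-(k+1)/n)\ge c\mu$. Thus Lemma~\ref{lem:metric} gives
\begin{equation}\label{equ:private}
\abs{N(u)\setminus N[v]}\ge c\mu\qquad\text{whenever $u$ and $v$ are neighbors.}
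\end{equation}
Let $M$ be the number of common neighbors of two distant points. Counting paths of length two with distant ends, we find
\[
nk\cdot c\mu\le n\,d_{\max}M\le nk^2.
\]
So $M$ has order $\mu^2/n$. Since $\sqrt n=o(\mu)$ and $\mu=o(n)$, we get $M\to\infty$ and $M=o(\mu)$.

{\bf Step II:} {\it Random elements of small support.}
If $u$ and $v$ are neighbors, then $\delta(u,v)\le2(g+k)$ by \eqref{equ:subdegree}. Hence $\chi=O(\mu)=o(n)$ by Lemma~\ref{lem:metric}, and Proposition~\ref{prop:chi}(2) provides a random element $\tau$ with $\mu\le\abs{\supp\tau}=O(\mu)$. Let $E_u$ be the event that $\tau$ moves $u$. Its probability $p$ does not depend on $u$, and has order $\mu/n$.

Let $a$ and $b$ be distant. There are $n\,d_{\max}$ ordered distant pairs, all in one orbit, and $\supp\tau$ contains $O(\mu^2)$ of them. So
\begin{equation}\label{equ:disjoint}
\Pr[E_a\cap E_b]=O(\mu^2/n^2)=o(p).
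\end{equation}
In particular the symmetric difference $E_a\triangle E_b$ has probability at least $p$. By Lemma~\ref{lem:metric},
\begin{equation}\label{equ:separated}
\Pr[E_j\triangle E_{j'}]\ge cp\qquad\text{whenever }j\ne j'.
\end{equation}
If $j$ is a common neighbor of $a$ and $b$, then its orbit under $G_{\{a,b\}}$ has length at most $M$. So Propositions~\ref{prop:castel} and~\ref{prop:chi}(2) give
\begin{equation}\label{equ:covered}
\Pr[E_j\setminus(E_a\cup E_b)]=O\bigl((g+M)/n\bigr)=o(p).
\end{equation}
Write $E\approx E'$ if $\Pr[E\triangle E']=o(p)$. By \eqref{equ:disjoint} and \eqref{equ:covered}, uniformly in distant $a,b$ and their common neighbors $j$,
\begin{equation}\label{equ:approx}
E_j\approx(E_j\cap E_a)\cup(E_j\cap E_b)\qquad\text{and}\qquad E_j\cap E_a\approx E_j\setminus E_b.
\end{equation}

{\bf Step III:} {\it Two points that are almost always moved together.}
Fix distant points $a,b$. For each of their $M$ common neighbors $j$, the set
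\[
\bigl(N(a)\setminus N[j]\bigr)\times\bigl(N(b)\setminus N[j]\bigr)
\]
has density at least $c$ in $N(a)\times N(b)$, by \eqref{equ:private}. Since $M\to\infty$, the sets belonging to two common neighbors $j\ne j'$ share an element $(u,v)$. Now $a$ is a common neighbor of the distant points $j$ and $u$, so $E_a\cap E_j\approx E_a\setminus E_u$ by \eqref{equ:approx}. Likewise $E_b\cap E_j\approx E_b\setminus E_v$. The same holds with $j'$ in place of $j$. Therefore
\[
E_j\approx(E_a\setminus E_u)\cup(E_b\setminus E_v)\approx E_{j'},
\]
contradicting \eqref{equ:separated}.
\end{proof}

\section{Orbits of subgroups of a minimal normal subgroup}\label{sec:entropy}

The remaining sections do not involve coverings. The following inequality says that a large subgroup of a minimal normal subgroup has large orbits in every action. It replaces all knowledge of the subgroups of simple groups.

\begin{prop}\label{prop:entropy}
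Let $G$ be a finite group acting on a nonempty finite set $\Lambda$, let $B$ be a minimal normal subgroup of $G$, and let $W\le B$. Then
\[
\mE_{u\in\Lambda}\log\abs{u^W}\ \ge\ \frac{\log\abs W}{\log\abs B}\;\mE_{u\in\Lambda}\log\abs{u^B}.
\]
\end{prop}
\begin{proof}
Write $\mH$ for Shannon entropy, and put $\lambda=(\mE_u\log\abs{u^B})/\log\abs B$. For a $B$-valued random variable $\xi$ with arbitrary distribution, put
\[
J(\xi)=\mH(u^\xi\mid u)\qquad\text{and}\qquad F(\xi)=J(\xi)-\lambda\,\mH(\xi),
\]
where $u$ is uniform in $\Lambda$ and independent of all other variables. If $\xi$ is uniform on $W$, then $F(\xi)=\mE_u\log\abs{u^W}-\lambda\log\abs W$. So it suffices to show that $F\ge0$.

As a continuous function of the distribution of $\xi$, the functional $F$ attains its minimum. It vanishes when $\xi$ is constant, and when $\xi$ is uniform on $B$. It is unchanged when $\xi$ is replaced by $b\xi$ or by $a^{-1}\xi a$, for fixed $b\in B$ and $a\in G$.

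We claim that if $\xi$ and $\xi'$ are independent minimizers of $F$, then $\zeta=\xi\xi'$ is a minimizer. The point $u^\xi$ is uniform, and $\xi'$ is independent of $(u,u^\xi)$. So $\mH(u^\zeta\mid u,u^\xi)=J(\xi')$. Applying the chain rule in two ways, we get
\begin{align*}
J(\xi)+J(\xi')&=\mH(u^\xi,u^\zeta\mid u)=J(\zeta)+\mH(u^\xi\mid u,u^\zeta)\\
&\ge J(\zeta)+\mH(u^\xi\mid u,\zeta)=J(\zeta)+\sum_z\Pr[\zeta=z]\,J(\xi_z),
\end{align*}
where $\xi_z$ has the distribution of $\xi$ conditioned on $\zeta=z$. On the other hand,
\[
\mH(\xi)+\mH(\xi')=\mH(\xi,\zeta)=\mH(\zeta)+\sum_z\Pr[\zeta=z]\,\mH(\xi_z).
\]
Hence $F(\xi)+F(\xi')\ge F(\zeta)+\sum_z\Pr[\zeta=z]\,F(\xi_z)\ge F(\zeta)+\min F$, which proves the claim.

Suppose that $\min F<0$, and let $\xi$ be a minimizer. It is not constant, and after a translation we may assume that it takes the value $1$ with positive probability. Let $\zeta$ be a product of independent copies of $a^{-1}\xi a$, one for each $a\in G$. Then $\zeta$ is a minimizer whose possible values include $1$ and a nontrivial conjugacy class of $G$. This class generates $B$, because $B$ is minimal normal. So the product of $k$ independent copies of $\zeta$ tends to the uniform distribution on $B$ as $k\to\infty$. All these products are minimizers, so $\min F=0$ by continuity, a contradiction.
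\end{proof}

\section{Proof of Theorem \ref{thm:centralizer}}\label{sec:centralizer}

The bound on the rank enters only through the following standard mixing estimate.

\begin{lem}\label{lem:mixing}
Let $G$ be primitive on $\Omega$, of degree $n\ge2$ and rank at most $R$, and put $m=n^{1/(R-1)}-1$. For nonempty $\Phi,\Psi\subseteq\Omega$ and a random $a\in G$,
\[
\Pr\Bigl[\abs{\Psi\cap\Phi^a}<\frac{\abs\Psi\abs\Phi}{2n}\Bigr]\le\frac{4n^2}{m\abs\Psi\abs\Phi}.
\]
\end{lem}
\begin{proof}
Let $V$ be a nontrivial irreducible submodule of $\mC^\Omega$, and let $v_i$ be the orthogonal projection to $V$ of the basis vector indexed by $i$. The vectors $v_i$ span $V$, have equal length and are permuted by $G$. By primitivity they are distinct. For fixed $i$, the products $\langle v_j,v_i\rangle$ with $j\ne i$ take at most $R-1$ values $z$, none of which is $\langle v_i,v_i\rangle$. The polynomial $\prod_z(\langle v,v_i\rangle-z)$ on $V$ thus vanishes at $v_j$ exactly when $j\ne i$. These $n$ polynomials are linearly independent and have degree at most $R-1$. So $n\le(\dim V+1)^{R-1}$, that is, $\dim V\ge m$.

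Decompose the orthogonal complement of the constants as an orthogonal sum of such submodules $V$. Let $\psi_V$ and $\phi_V$ be the components of the indicator functions of $\Psi$ and $\Phi$. Then
\[
\abs{\Psi\cap\Phi^a}-\frac{\abs\Psi\abs\Phi}n=\sum_V\langle\psi_V,\phi_V^a\rangle .
\]
By Schur orthogonality, the term indexed by $V$ has root mean square $\|\psi_V\|\|\phi_V\|/\sqrt{\dim V}$. By the triangle and Cauchy--Schwarz inequalities, the sum has mean square at most $\abs\Psi\abs\Phi/m$. Now apply Chebyshev's inequality.
\end{proof}

The idea of the proof is as follows. A counterexample gives a large subgroup $W\le B$ with bounded orbits on a dense set $\Phi$. If $W$ fixed $\Phi$ pointwise, then by Proposition~\ref{prop:entropy}, intersecting a set $\Psi$ with a suitable translate of $\Phi$ would reduce $\log[B:B_\Psi]$ by a constant factor. This can happen only $O(\log\log n)$ times before $\Psi$ becomes empty, whereas Lemma~\ref{lem:mixing} keeps $\Psi$ nonempty for a constant multiple of $\log n$ steps. To allow bounded orbits in place of fixed points, we use truncated versions of $\log[B:B_\Psi]$.

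\begin{proof}[Proof of Theorem \ref{thm:centralizer}]
Throughout, $n$ is large in terms of $\eps$, $\alpha$ and $R$. Suppose that the set $h^B$ of $B$-conjugates of $h$ has more than $\abs B^{2\alpha}$ elements. Put $K=(2/\eps)^{1/\alpha}$.

{\bf Step I:} {\it There are $W\le B$ and $\Phi\subseteq\Omega$ with $\abs W\ge\abs B^\alpha$ and $\abs\Phi\ge\eps n/2$, such that $\abs{i^W}\le K$ for all $i\in\Phi$.}
For $S\subseteq\Omega$ put $\mathcal C_S=h^B\cap G_S$. If $\mathcal C_S$ is nonempty, then the mean of $\abs{\mathcal C_{S\cup\{i\}}}/\abs{\mathcal C_S}$ over $i\in\Omega$ is at least $\eps$. So the set
\[
\Phi_S=\bigl\{i\in\Omega:\abs{\mathcal C_{S\cup\{i\}}}\ge\tfrac\eps2\abs{\mathcal C_S}\bigr\}
\]
has at least $\eps n/2$ elements. Start with $S=\emptyset$. As long as $\Phi_S$ contains a point whose $B_S$-orbit is longer than $K$, add such a point to $S$. Each step divides $\abs{B_S}$ by more than $K$, so the process stops with $K^{\abs S}\le\abs B$. Then
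\[
\abs{\mathcal C_S}\ge(\eps/2)^{\abs S}\abs B^{2\alpha}=K^{-\alpha\abs S}\abs B^{2\alpha}\ge\abs B^\alpha.
\]
Since $\mathcal C_S\subseteq hB\cap G_S$ lies in a single coset of $B_S$, we may take $W=B_S$ and $\Phi=\Phi_S$.

{\bf Step II:} {\it Choosing a translate.}
For $S\subseteq\Omega$ put $w(S)=\log[B:B_S]$. Call $\Psi\subseteq\Omega$ \emph{large} if $\abs\Psi\ge n^{1-1/(2R)}$. We claim that, for every nonempty $S$ and every large $\Psi$, there is an $a\in G$ such that $V=a^{-1}Wa$ satisfies
\begin{equation}\label{equ:good-a}
\log[V:V_S]\ge\frac\alpha2\,w(S)\qquad\text{and}\qquad\abs{\Psi\cap\Phi^a}\ge\frac\eps4\abs\Psi.
\end{equation}
Let $a$ be random. By Proposition~\ref{prop:entropy}, applied to the cosets of $G_S$, the mean of $\log[V:V_S]$ is at least $\alpha w(S)$. As $V\le B$, this variable never exceeds $w(S)$. So the first inequality holds with probability at least $\alpha/2$. By Lemma~\ref{lem:mixing}, in which $m\ge n^{1/R}$ for large $n$, the second fails with probability at most $(8/\eps)n^{-1/(2R)}<\alpha/2$. The claim follows.

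{\bf Step III:} {\it A potential function.}
Put $q=8/\alpha$ and $L_t=q^t\sqrt{\log n}$. Let $T$ be the largest integer with $L_T\le\frac12\log n$, so that $T=(\log\log n)/(2\log q)+O(1)$. For nonempty $\Psi\subseteq\Omega$ and $0\le t\le T$, define
\[
\gamma_t(\Psi)=\max_{S\subseteq\Psi}\bigl(w(S)-L_t\abs S\bigr),
\qquad
P(\Psi)=\sum_{t=0}^T\log\gamma_t(\Psi).
\]
Since $B$ is transitive, $w(S)=\log n$ when $\abs S=1$. Hence
\[
1\le\tfrac12\log n\le\gamma_T(\Psi)\le\dots\le\gamma_0(\Psi)\le\log\abs B\le\log^4n,
\]
and so
\begin{equation}\label{equ:P-range}
0\le P(\Psi)=O\bigl((\log\log n)^2\bigr).
\end{equation}
The $\lfloor T/2\rfloor$ ratios $\gamma_{t-1}(\Psi)/\gamma_{t+1}(\Psi)$ with $t$ odd and $t<T$ have product at most $\log^4n$. So the least of them is at most $q^{16+o(1)}$. With $Q=q^{17}$, there is therefore an index $t$, depending on $\Psi$, such that $1\le t<T$ and
\begin{equation}\label{equ:good-t}
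\gamma_{t-1}(\Psi)\le Q\,\gamma_{t+1}(\Psi).
\end{equation}

{\bf Step IV:} {\it Every large $\Psi$ has a subset $\Psi'$ with $\abs{\Psi'}\ge\frac\eps4\abs\Psi$ and $P(\Psi')\le P(\Psi)-\alpha/(4Q)$.}
Take $t$ as in \eqref{equ:good-t}, and let $S\subseteq\Psi$ attain $\gamma_{t+1}(\Psi)$. Then $S$ is nonempty, and $w(S)$ is at least $\gamma_{t+1}(\Psi)$ and at least $L_{t+1}\abs S$. Thus
\begin{equation}\label{equ:S}
\gamma_t(\Psi)\le\gamma_{t-1}(\Psi)\le Q\,w(S)\qquad\text{and}\qquad L_t\abs S\le\frac\alpha8\,w(S).
\end{equation}
Choose $a$ and $V$ as in \eqref{equ:good-a}. Put $\Psi'=\Psi\cap\Phi^a$, and let $S'\subseteq\Psi'$ attain $\gamma_t(\Psi')$. Since $w(S')\ge L_t\abs{S'}$, we have
\[
\abs{S'}\sqrt{\log n}\le(L_t-L_{t-1})\abs{S'}\le w(S')-L_{t-1}\abs{S'}\le\gamma_{t-1}(\Psi)\le Q\,w(S).
\]
The $V$-orbit of each point of $S'\subseteq\Phi^a$ has length at most $K$. So, for large $n$,
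\[
\log[V:V_{S'}]\le\abs{S'}\log K\le\frac\alpha8\,w(S).
\]
As $V\le B$, it follows that
\begin{align*}
w(S\cup S')-w(S')&=\log[B_{S'}:B_{S\cup S'}]\ge\log[V_{S'}:V_{S\cup S'}]\\
&\ge\log[V:V_S]-\log[V:V_{S'}]\ge\frac{3\alpha}8\,w(S).
\end{align*}
Together with \eqref{equ:S}, this gives
\[
\gamma_t(\Psi)\ge w(S\cup S')-L_t\abs S-L_t\abs{S'}
\ge\gamma_t(\Psi')+\frac\alpha4\,w(S)
\ge\gamma_t(\Psi')+\frac\alpha{4Q}\,\gamma_t(\Psi).
\]
So $\log\gamma_t(\Psi')\le\log\gamma_t(\Psi)-\alpha/(4Q)$. No other term of $P$ increases on passing to a subset, so $\Psi'$ is as required.

{\bf Step V:} {\it Iteration.}
Starting from $\Psi=\Omega$, we can apply Step IV at least $(\log n)/(2R\log(4/\eps))$ times before the set ceases to be large. Hence $P(\Omega)$ is at least a positive constant multiple of $\log n$. For large $n$ this contradicts \eqref{equ:P-range}.
\end{proof}

\end{document}
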